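\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[body={15cm,22cm},centering]{geometry}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Wc}{\mathcal W}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{Step} #1.}
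\newcommand{\heading}[1]{\par\medskip\noindent\textbf{#1.}\par\nobreak\smallskip}

\title{Dynamical breakdown of Batchelor's formula for sedimentation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider identical rigid spheres settling in a Stokes fluid, with full hydrodynamic interactions and no noise. Batchelor's value $1-6.55\phi$ for the mean settling speed at volume fraction $\phi$ presupposes that the spheres are uniformly distributed. We prove that the dynamics destroys this distribution, and we identify the one that replaces it.

The spheres settle in a horizontally periodic column of width $L$. In the dilute limit followed by the large-volume limit, the pair distribution solves an explicit Fokker--Planck equation on the time scale $(\phi\log L)^{-1}$, and it relaxes to the Batchelor--Green distribution. Once an exceptional set of realizations is discarded, the first-order settling coefficient moves from Batchelor's $6.55$ to the value $3.87$ predicted by Cichocki and Sadlej. The same pair distribution is a lower bound when the thermodynamic limit is taken first.

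The proof rests on an approximate Liouville theorem for three spheres, valid up to contact, and on a Coulomb logarithm that makes distant encounters dominate close ones.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

This paper concerns the microstructure that a dilute suspension builds up as it settles, and its effect on the settling speed. Batchelor~\cite{B72} expressed the first correction to the Stokes velocity as a renormalized integral against the pair distribution, and Duerinckx and Gloria~\cite{DG} have recently proved this formula. In both works the pair distribution is prescribed, and the familiar coefficient $6.55$ corresponds to the uniform one. For colloids, Brownian motion enforces this choice. For non-Brownian particles nothing does: two identical spheres fall without relative motion, so the two-body dynamics preserves \emph{every} pair distribution. This indeterminacy was already apparent in Batchelor's work~\cite{B72,BW}.

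We determine the selected distribution from the equations of motion. Theorem~\ref{th:kin} derives a kinetic equation for the pair distribution and the resulting time-dependent settling coefficient. Theorem~\ref{th:relax} gives their long-time limits. Theorem~\ref{th:thermo} shows that Batchelor's ensemble is also destroyed in an infinitely long suspension.

\subsection{Model and main results}
Let $\Cc_L:=\T_L^2\times\R$ with $\T_L:=\R/L\mathbb Z$. Points are written $(y,z)$, and gravity is along the unit vector $e$ of the $z$-axis, so $z$ increases downwards. We write $B(x)$ for the unit ball at $x$, and $|B|=\frac{4\pi}3$.

\heading{Equations of motion}
Given $N$ disjoint balls $B(x_i)$, the fluid velocity solves
\begin{equation}\label{eq:stokes}
\left\{\begin{array}{ll}
-\triangle u+\nabla p=0,\quad\Div u=0,&\text{outside the balls},\\
\nabla u+\nabla u^T=0,&\text{in the balls},\\
6\pi e+\int_{\partial B(x_i)}\sigma(u,p)\nu=0,\quad\int_{\partial B(x_i)}(\cdot-x_i)\times\sigma(u,p)\nu=0,&1\le i\le N,
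\end{array}\right.
\end{equation}
where $\sigma(u,p)$ is the Cauchy stress. We require $\nabla u\in L^2(\Cc_L)$ and zero flux through horizontal sections, which produces the backflow. The solution is unique up to a horizontal constant, which affects neither relative positions nor settling speeds. The spheres move according to
\[\dot x_i=b_i(x_1,\ldots,x_N):=\fint_{B(x_i)}u.\]
The variational form of~\eqref{eq:stokes} defines $b$ for all configurations. Should a contact occur, we continue the motion by any measurable choice of Filippov solutions~\cite{Fil}; the results do not depend on that choice. Overlapping balls would move as one body, so overlaps never form.

A single sphere falls at a speed $V_{S,L}=1+O(L^{-1})$. We set
\[\Wc(t):=\sum_{i=1}^N\big(e\cdot b_i(x_1(t),\ldots,x_N(t))-V_{S,L}\big),\]
so that the mean settling speed is $V_{S,L}+\frac1N\E[\Wc(t)]$. We denote by $r_*(t)$ the separation vector of a closest pair, defined up to sign.

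\heading{Initial ensemble and order of limits}
At time $0$ the centers are uniform in $(\T_L^2\times[0,H])^N$, conditioned on the balls being disjoint. This is Batchelor's ensemble, and it is the only source of randomness. The intensity is $\lambda:=N/(L^2H)$ and the volume fraction is $\phi:=\lambda|B|$. As in the definition of a virial coefficient, we let $\phi\downarrow0$ before making the system large:
\[\Lim\,a_{L,N,\phi}=a\qquad\text{means}\qquad\lim_{L\uparrow\infty}\limsup_{N\uparrow\infty}\limsup_{\phi\downarrow0}|a_{L,N,\phi}-a|=0.\]

\heading{Two-sphere functions}
Consider two spheres in $\R^3$ with separation $r=s\hat r\in\Oc:=\{|r|>2\}$, where $s=|r|$. Under gravity, both move with velocity $e+V(r)$, where
\[V(r)=\big(v_\parallel(s)\,\hat r\otimes\hat r+v_\perp(s)(\Id-\hat r\otimes\hat r)\big)e,\qquad v(r):=e\cdot V(r).\]
If instead they are force-free and torque-free in a linear flow with trace-free gradient $\Gamma$, their relative velocity is
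\[F(r)\Gamma=\Gamma r-\tfrac12\big(\sA(s)\,\hat r\otimes\hat r+\sB(s)(\Id-\hat r\otimes\hat r)\big)(\Gamma+\Gamma^T)r.\]
The Batchelor--Green distribution~\cite{BG2} is
\[q(r):=\frac1{1-\sA(s)}\exp\Big(\int_s^\infty\frac{3(\sB-\sA)(s')}{s'(1-\sA(s'))}\,ds'\Big).\]
A direct computation gives its characteristic property,
\begin{equation}\label{eq:BG}
\Div_r\big(q\,F\Gamma\big)=0\qquad\text{for every trace-free $\Gamma$}.
\end{equation}
We take the following facts from the classical solution of the two-sphere problem; see \cite{SJ,GCB,B72} for $V$, \cite{BG1,BG2} for $\sA,\sB,q$, and the account in~\cite{KK}. There is $c>0$ such that, for all $s>2$,
\begin{equation}\label{eq:signs}
v_\parallel>v_\perp\ge\tfrac cs,\qquad1-\sA\ge c\min\{s-2,1\},\qquad0\le\sB\le1-c.
\end{equation}
Moreover, as $s\uparrow\infty$, with expansions that can be differentiated,
\begin{equation}\label{eq:far}
\begin{gathered}
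V=\tfrac3{4s}(\Id+\hat r\otimes\hat r)e+O(s^{-3}),\qquad q=1+\tfrac{25}2s^{-6}+O(s^{-7}),\\
\sA=5s^{-3}+O(s^{-5}),\qquad\sB=O(s^{-5}).
\end{gathered}
\end{equation}
Since
\begin{equation}\label{eq:qode}
\big(s^3(1-\sA)q\big)'=3s^2(1-\sB)q,
\end{equation}
the bounds~\eqref{eq:signs} and $1-\sA\lesssim s-2$ (Lemma~\ref{lem:tame}) give $q\lesssim(s-2)^{c'-1}$ near contact, for some $c'>0$. In particular $q-1\in L^1(\Oc)$.

Let $\Gc$ be the Stokeslet, let $\varsigma$ be the uniform probability measure on the unit sphere, and set $v^0:=6\pi\,e\cdot(\varsigma*\varsigma*\Gc)e$. For a pair distribution $g$ on $\Oc$, Batchelor's formula gives the mean settling speed $1-\alpha[g]\phi$, where
\begin{equation}\label{eq:alpha}
\alpha[g]:=5-\frac1{|B|}\int_\Oc(v-v^0)-\frac1{|B|}\int_\Oc v\,(g-1).
\end{equation}
The published numerical values are $\alpha[1]\approx6.55$~\cite{B72} and $\alpha[q]\approx3.87$~\cite{CS}.

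\heading{Main results}
For a unit vector $\omega$, set $\Gamma_\omega:=(e-(e\cdot\omega)\omega)\otimes\omega$, and define
\begin{equation}\label{eq:D}
\Dc(r):=\frac9{2|V(r)|}\int_{\mathbb S^2\cap V(r)^\perp}F(r)\Gamma_\omega\otimes F(r)\Gamma_\omega\,d\omega,\qquad\Lc\psi:=\frac1q\Div(q\Dc\nabla\psi),
\end{equation}
where $d\omega$ is arc length. Let $T_\tau$ be the semigroup of the diffusion generated by $\Lc$, killed when it has left every compact subset of $\Oc$. It acts on $L^1(q\,dr)$, cf.~Section~\ref{sec:FP}, and we set
\[g_\tau:=q-q\,T_\tau\big(1-\tfrac1q\big).\]
This function solves the Fokker--Planck equation
\begin{equation}\label{eq:FP}
\partial_\tau g=\Div\Big(q\Dc\nabla\frac gq\Big),\qquad g_0=1.
\end{equation}

\begin{theor}[Kinetic limit]\label{th:kin}
Let $\tau\ge0$ and $t=\tau/(\lambda\log L)$.
\begin{enumerate}[(i)]
\item For every even $\psi\in C_c(\R^3)$,
\[\Lim\ \frac2{N\lambda}\E\big[\psi(r_*(t))\big]=\int_\Oc\psi\,g_\tau.\]
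\item There is an absolute constant $M_0$ such that, for every $M\ge M_0$,
\[\Lim\ \frac1{N\phi}\E\big[\Wc(t)\mathbf1_{|\Wc(t)|\le M}\big]=-\alpha[g_\tau],\qquad\Lim\ \frac1{N\phi}\mathbb P\big[|\Wc(t)|>M\big]=0.\]
\end{enumerate}
\end{theor}

At $\tau=0$ this is Batchelor's result. The next statement describes its fate.

\begin{theor}[Relaxation]\label{th:relax}
The map $\tau\mapsto\alpha[g_\tau]$ is continuous, and
\[\lim_{\tau\uparrow\infty}\int_\Oc v\,|g_\tau-q|=0,\qquad\text{hence}\qquad\lim_{\tau\uparrow\infty}\alpha[g_\tau]=\alpha[q].\]
\end{theor}

Finally, one inequality survives when $N\uparrow\infty$ at fixed volume fraction. It concerns the full two-point density, with nothing discarded.

\begin{theor}[Infinite column]\label{th:thermo}
With $t$ as above, for every even $\psi\in C_c(\R^3)$ with $\psi\ge0$,
\[\liminf_{L\uparrow\infty}\liminf_{\phi\downarrow0}\liminf_{N\uparrow\infty}\ \frac1{N\lambda}\E\Big[\sum_{i\ne j}\psi(x_i(t)-x_j(t))\Big]\ge\int_\Oc\psi\,g_\tau.\]
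\end{theor}

As $q>1$ on an open set, Theorems~\ref{th:relax} and~\ref{th:thermo} show that an infinitely long suspension leaves Batchelor's ensemble by an amount that does not vanish with $\phi$.

\begin{rem}[Scope]\label{rem:scope}
\begin{enumerate}[---]
\item The truncation in Theorem~\ref{th:kin}(ii) keeps all realizations with at most one interacting pair, which are those that Batchelor's formula describes. We cannot remove it. Three spheres might be captured in a bound state after a close encounter. We prove that such events are negligible in probability, but not that their contribution to $\Wc$ is uniformly integrable.
\item The joint limit in a box much wider than the interparticle distance is not treated.
\item The inequalities~\eqref{eq:signs} come from exact solutions, their asymptotics and their numerical tabulation. We use them as published. The values $6.55$ and $3.87$ are quoted, and play no role in the proofs.
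\end{enumerate}
\end{rem}

\subsection{Mechanism and strategy}
A close pair falls faster than isolated spheres, so it travels through them like a particle in a Lorentz gas. A sphere passed at distance $\beta\gg1$ exerts a strain of order $\beta^{-2}$ during a time of order $\beta$, and changes the separation by $O(\beta^{-1})$. The variance accumulated per unit time is
\[\lambda\int_1^L\beta^{-2}\,\beta\,d\beta=\lambda\log L.\]
This infrared divergence has no counterterm: it sets the time scale. It also means that the pair evolves mostly under locally linear flows, all of which preserve $q$ by~\eqref{eq:BG}.

Three difficulties remain. First, the absolute value of Batchelor's integrand has an integral of order $L^2$. Pairs of size $L$ must therefore be controlled precisely, although their encounters are not perturbative. We show that three-body scattering preserves an explicit flux measure up to an error that is bounded uniformly in $L$, hence negligible compared with $\log L$ (Proposition~\ref{prop:flux}). Second, $q$ is singular at contact, so no minimal gap can be assumed. Third, the limiting diffusion reaches infinity in finite time, and wide pairs may rise and meet the same spheres again. We must exclude that they come back with a memory of their past. This follows from a bound on upward speeds and from a Lyapunov function at infinity (Lemma~\ref{lem:noreturn} and Proposition~\ref{prop:marked}).

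\subsection{Relation to the literature}
\noindent\emph{Prescribed statistics.} Duerinckx and Gloria construct the infinite-volume settling speed and justify Batchelor's formula in~\cite{DG}, and they bound velocity fluctuations in~\cite{DG22}. Hillairet and H\"ofer~\cite{HH} treat well-separated configurations. These results are instantaneous. They hold in more general geometries than ours, but they do not address which statistics occur.

\smallskip\noindent\emph{Dynamics.} The mean-field theory of~\cite{Hof,Mec,HS} follows the one-particle density of an inhomogeneous cloud. It does not resolve correlations at the scale of the radius.

\smallskip\noindent\emph{Physical predictions.} Koch and Shaqfeh~\cite{KS} attributed the microstructure to encounters between a pair and a third sphere. The closest work is that of Cichocki and Sadlej~\cite{CS}. They postulated a steady state with integrable correlations, deduced its pair distribution from a BBGKY hierarchy, and computed the coefficient $3.87$. The prediction of the final state is theirs. What we add is the evolution equation, its time scale, and a derivation with no hypothesis on the evolved state. Drift-diffusion equations for pairs in an \emph{imposed} random flow appear in~\cite{BKL,PKR}.

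\smallskip\noindent\emph{Methods.} Passing through a Lorentz gas and a grazing limit is classical in kinetic theory~\cite{Gal,DR}. The variational estimate~\eqref{eq:quad} is in the spirit of Rotne and Prager~\cite{RP}, and the locality argument for Theorem~\ref{th:thermo} is in the spirit of Lanford~\cite{Lan}.

\section{Hydrodynamic interactions in the column}\label{sec:hydro}

Throughout, $L$ is large, and constants do not depend on $L$ unless this is stated. For a length $a$, we write $a_L:=\min\{a,L\}$.

\subsection{Variational structure}
Consider divergence-free fields with $\nabla w\in L^2$ and zero vertical flux, modulo horizontal constants, with scalar product $\langle w,w'\rangle=\int\nabla w:\nabla w'$. Let $P$ be the orthogonal projection onto fields that are rigid in each ball, and let $P^\perp=1-P$. Given forces $f=(f_i)$ with vertical sum, call $w$ \emph{$f$-admissible} if $\langle w,w'\rangle=\sum_if_i\cdot w'(x_i)$ for all $w'$ in the range of $P$. Then $Pw$ is the flow driven by these forces. If $w'$ is $f'$-admissible, then for every $w$,
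\begin{equation}\label{eq:quad}
\Big|\sum_if_i'\cdot(Pw)(x_i)-\langle w',w\rangle\Big|=|\langle P^\perp w',P^\perp w\rangle|\le\|P^\perp w'\|\,\|P^\perp w\|.
\end{equation}
The same holds in $\R^3$. To bound $\|P^\perp w\|$, we subtract from $w$ a divergence-free cut-off of its non-rigid part. A nearly touching pair is enclosed in one cut-off ball, so such bounds are uniform in its gap.

The Green function $G$ of the column is even. By scaling and Fourier series in $y$,
\begin{equation}\label{eq:green}
|\nabla^k(G-\Gc)(x)|\lesssim L^{-1-k}\ \ (|x|\le\tfrac L2,\ k\ge0),\qquad|\nabla^kG(x)|\lesssim|x|_L^{-1-k}\ \ (k\ge1).
\end{equation}
Its horizontal average is $-\frac{|z|}{2L^2}(\Id-e\otimes e)$, and $|\nabla^k(Ge)(x)|\lesssim|x|^{-1-k}e^{-c|x|/L}$ for $k\ge0$.

\begin{lem}[Decoupling]\label{lem:dec}
Let $n$ spheres form groups separated by empty horizontal slabs of height at least $D\ge L$. Then $u$ differs by at most $C_ne^{-cD/L}$ in norm from the sum of the flows of the isolated groups. Each of these flows converges exponentially, on the scale $L$, to horizontal constants as $z\to\pm\infty$. For a group of one or two spheres, the two constants coincide and the spheres have the same velocity.
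\end{lem}

\begin{proof}
By Sobolev's inequality, each isolated flow has norm at most $C_n$. In an empty slab, its horizontal average is a horizontal constant, since there is no vertical flux and no horizontal force. The other Fourier modes decay exponentially. The sum of the isolated flows is admissible, and it becomes rigid in all balls if each term is cut off to its limiting constants in the adjacent slabs. This gives the estimate. For one or two spheres, uniqueness shows that the flow is even about the midpoint.
\end{proof}

Normalizing these constants to zero, we denote by $V_L(r)$ the velocity of an isolated pair relative to an isolated sphere, and we set $v_L:=e\cdot V_L$.

\subsection{Three spheres}
Label three spheres so that $r=x_1-x_2$ is the shortest separation, let $X$ be the midpoint of this pair, and set
\[x:=X-x_3,\qquad D:=|x|,\qquad s:=|r|,\qquad\xi:=s-2.\]
We assume $D\ge K$, where $K$ is a large absolute constant. In the region $s\le D_L/10$, the \emph{scaled derivatives} are $D_L\nabla_x$, $\nabla_{\hat r}$ and $\xi\partial_\xi$. In the region $s\ge10$, they are $s_L\nabla_{x_i}$. A function is \emph{tame} if its scaled derivatives of every order $k$ are $O_k(D^C)$, with $C$ independent of $k$. We use repeatedly the Landau--Kolmogorov inequality in the following form.
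\begin{equation}\label{eq:interp}
\begin{minipage}{0.85\textwidth}\itshape
If a tame function is $O(\delta)$ on a ball of fixed size in the scaled variables, with $\delta\le1$, then its scaled derivatives at the center are $O_\eps(\delta^{1-\eps}D^\eps)$ for every $\eps>0$.
\end{minipage}
\end{equation}

For a Stokes flow $w$ on $B_{3s}(X)$, set $[w]:=\sup_{B_{3s}(X)}|\nabla w|$. Let $\Rc_i[w]$, $i=1,2$, be the velocities of the pair when it is freely suspended in $w$ in the whole space. Thus $\Rc_i[w]=(P\tilde w)(x_i)$ for any divergence-free cut-off $\tilde w$ of $w$, and $|\Rc_i[w]-w(x_i)|\lesssim[w]$. By symmetry of $P$, the whole-space flow driven by forces $f_1,f_2$ is $\Gc*\Lambda_f$, for a distribution $\Lambda_f$ on the two spheres such that
\[\Lambda_f(w)=f_1\cdot\Rc_1[w]+f_2\cdot\Rc_2[w].\]
For one sphere, the corresponding distribution is $f\varsigma(\cdot-x_i)$. The next lemma is proved in Appendix~\ref{app}.

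\begin{lem}\label{lem:tame}
\begin{enumerate}[(i)]
\item The relative velocities $b_i-b_j$ and the function $V_L$ are tame. In $\R^3$, if $|w|\le1$ on $B_{3s}(X)$, all derivatives of $V$ and $\Rc_i[w]$ with respect to $s\nabla_X,\nabla_{\hat r},\xi\partial_\xi$ are $O(s^C)$.
\item We have $|\hat r\cdot(\Rc_1-\Rc_2)[w]|\lesssim\xi[w]$.
\end{enumerate}
\end{lem}

Let $w_{12}$ and $w_3$ be the convolutions of $G$ with the whole-space force distributions of the settling pair and of the third sphere.

\begin{lem}[A pair and a distant sphere]\label{lem:pair}
For $s\le D_L/10$,
\begin{align*}
\dot r&=(\Rc_1-\Rc_2)[w_3]+O(sD_L^{-5}),\\
\dot x&=V_L(r)+\tfrac12(\Rc_1+\Rc_2)[w_3]-\textstyle\fint_{\partial B(x_3)}w_{12}+O(D_L^{-4}),
\end{align*}
and the radial component of the first error is $O(\xi D_L^{-5})$. In particular $|\dot\xi|\lesssim\xi$. Moreover, $V_L=V+O(L^{-1})$ for $s\le L/10$.
\end{lem}

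\begin{proof}
The field $w=w_{12}+w_3$ is admissible. Near the pair, and near the third sphere, it is the sum of a whole-space solution and of a Stokes flow with gradient $O(D_L^{-2})$. Hence $\|P^\perp w\|\lesssim D_L^{-2}$. Construct $w'$ in the same way from forces $f'$, and let $\omega$ be a unit vector.

For $f'=(\frac\omega2,\frac\omega2,-\omega)$, we have again $\|P^\perp w'\|\lesssim D_L^{-2}$. For $f'=(\omega,-\omega,0)$, we have $|\Lambda_{f'}(\cdot)|\lesssim s[\,\cdot\,]$, so $\|P^\perp w'\|\lesssim sD_L^{-3}$ by~\eqref{eq:green}. If $\omega=\hat r$, Lemma~\ref{lem:tame}(ii) replaces $s$ by $\xi$. These are the stated errors in~\eqref{eq:quad}.

The cross terms in $\langle w',w\rangle$ give the terms containing $w_3$ and $w_{12}$. The self-interaction terms do not contribute to $\dot r$, as $w_{12}$ is even about $X$. They contribute to $\dot x$ a function of $r$ alone, equal to $V+O(L^{-1})$ by~\eqref{eq:green}. Letting $D\uparrow\infty$ identifies it with $V_L+O(L^{-4})$.
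\end{proof}

\begin{lem}[One reflection is incompressible]\label{lem:refl}
For $s\ge10$, we have $|b_i-b_j|\lesssim s_L^{-1}$. Modulo a common translation, $b=b^1+O(s_L^{-7})$, where $b^1$ is tame and divergence-free on configuration space. Likewise $\Rc[w]=\Rc^1[w]+O(s^{-5}[w])$, where $\Rc^1[w]$ is divergence-free in $(x_1,x_2)$ and satisfies the derivative bounds of Lemma~\ref{lem:tame}(i).
\end{lem}

\begin{proof}
Let $w^0=6\pi\sum_k(G*\varsigma)(\cdot-x_k)e$, and let $w^0_j$ be $w^0$ minus the whole-space flow of sphere $j$. Then $|\nabla w^0_j|\lesssim s_L^{-2}$ near $B(x_j)$. Let $\Gc*\Lambda_j$ be the whole-space disturbance caused by a free sphere at $x_j$ in the flow $w_j^0$. The distribution $\Lambda_j$ has size $O(s_L^{-2})$ and annihilates rigid motions. So $w^1=w^0+\sum_jG*\Lambda_j$ is admissible and $\|P^\perp w^1\|\lesssim s_L^{-5}$. Apply~\eqref{eq:quad} with $w'$ generated by uniform surface forces, for which $\|P^\perp w'\|\lesssim s_L^{-2}$. This gives the approximation with $b_i^1=\fint_{\partial B(x_i)}w^1$, and the bound on $b_i-b_j$.

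Each term of $b_i^1$ involves a source $k$ and possibly a reflector $j$. If $i$ is neither of them, the term is the average over $\partial B(x_i)$ of a divergence-free field independent of $x_i$, so its $x_i$-divergence vanishes. Any other term is constant or is an even function $h(x_i-x_l)$ of one separation. The same function $h(x_l-x_i)$ then appears in $b^1_l$, and the two divergences cancel because $\Div h$ is odd.

For $\Rc[w]$, add to $w$ its reflections by the two spheres. The resulting field satisfies $\|P^\perp w^1\|\lesssim s^{-3}[w]$. Its average over $\partial B(x_i)$ is divergence-free in $x_i$, since the reflection by sphere $i$ has zero average there. We conclude again by~\eqref{eq:quad}.
\end{proof}

We also record the static form of Batchelor's formula in the column.

\begin{lem}\label{lem:static}
We have $-CL^{-1}\le v_L(r)\le Cs_L^{-1}$, and $\int_{\Cc_L\setminus B_2}v_L\to-|B|\alpha[1]$ as $L\uparrow\infty$.
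\end{lem}

\begin{proof}
Let $v_L^0=6\pi\,e\cdot(\varsigma*\varsigma*G)e$. For $s\ge10$, estimate~\eqref{eq:quad} with uniform surface forces gives $v_L=v_L^0+O(s_L^{-4})$. Together with Lemma~\ref{lem:pair} and $v\ge0$, this proves the bounds. Using Lemma~\ref{lem:dec} for $s\ge L\log^2L$, we get $|v_L-v^0_L|\lesssim s^{-7/2}$ for all $s>2$. Since $\int_{\Cc_L}v_L^0=0$, dominated convergence gives
\[\int_{\Cc_L\setminus B_2}v_L\ \to\ \int_\Oc(v-v^0)-\int_{B_2}v^0.\]
For $s<2$, the spherical mean of $v^0$ is $1-\frac s4$, so the last integral equals $5|B|$.
\end{proof}

\section{Three-body scattering}\label{sec:scat}

We now study the encounter of a pair with a single sphere. We work modulo translations and permutations, and we identify $r$ with $-r$.

\subsection{An approximate Liouville theorem}
Let $q_L:=1+(q-1)\chi(s/L)$, where $\chi$ is a smooth cut-off equal to $1$ on $[0,\frac1{10}]$ and to $0$ on $[\frac14,\infty)$. Let $\eta$ be a fixed smooth symmetric cut-off, equal to $0$ for $D\le K$ and to $1$ for $D\ge10K$. Set
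\[Q:=\eta\prod_{i<j}q_L(x_i-x_j).\]

\begin{prop}\label{prop:liouville}
We have $\iint|\Div(Qb)|\,dx\,dr\le C$, uniformly in $L$. For $r$ in a compact subset of $\Oc$, we also have $|\Div(Qb)|\lesssim|x|^{-3}$.
\end{prop}

\begin{proof}
Write $\xi_-=\min\{\xi,1\}$. Below, $\eps>0$ is arbitrarily small, so that $q\xi_-^{-\eps}$ is integrable near contact.

\step1 A pair in an ambient flow.\\
Let $\Ec[w]:=q^{-1}\Div_{x_1,x_2}(q\Rc[w])$. We claim that
\begin{equation}\label{eq:Ew}
|\Ec[w]|\lesssim\xi_-^{-\eps}s^{-4+\eps}\sup_{B_{3s}(X)}|\nabla^3w|.
\end{equation}
First, $|\Ec[w]|\lesssim\xi_-^{-\eps}s^{-6+\eps}[w]$. For $s\ge10$, this follows from Lemma~\ref{lem:refl}, \eqref{eq:interp} and $q'=O(s^{-7})$. For $s\le10$, Lemma~\ref{lem:tame} and~\eqref{eq:interp} bound the divergence of $\Rc[w]$ by $\xi^{-\eps}[w]$. They also give $|\sA'|\lesssim\xi^{-\eps}$, hence $|q'/q|\lesssim\xi^{-1-\eps}$ by~\eqref{eq:signs}, and this factor multiplies a radial velocity $O(\xi[w])$.

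Next, $\Ec[w]=0$ for affine $w$, by~\eqref{eq:BG} and because the midpoint moves with velocity $w(X)$. Also, $\Ec[w]=0$ if $w$ is even about $X$. Indeed, reflecting configurations through this point leaves the velocities unchanged, so it reverses the sign of the divergence, while it only exchanges the two spheres. Taylor polynomials of Stokes flows are Stokes flows. We may thus subtract from $w$ its Taylor polynomial of degree two, and~\eqref{eq:Ew} follows.

\step2 The region $K\le D\le L\log^2L$.\\
Here $D_L\gtrsim D^{1-\eps}$ and $s_L\gtrsim s^{1-\eps}$. The term containing $\nabla\eta$ has a bounded integral, so we ignore $\eta$. The two factors of $Q$ involving $x_3$ contribute $O(D^{-7})$ to $Q^{-1}\Div(Qb)$.

If $s\le D^{5/8}$, we use Lemma~\ref{lem:pair}. The terms $V_L$ and $\fint w_{12}$ are divergence-free in $x$, the terms in $w_3$ give $\Ec[w_3]$, and the errors are differentiated by~\eqref{eq:interp}. Hence
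\[Q^{-1}|\Div(Qb)|\lesssim\xi_-^{-\eps}D^\eps\big(s^{-4}D^{-4}+D^{-5}\big).\]
If $s\ge D^{5/8}$, Lemma~\ref{lem:refl}, \eqref{eq:interp} and $|\nabla q_L|\lesssim s^{-7}$ give
\[Q^{-1}|\Div(Qb)|\lesssim D^\eps s^{-8}.\]
In both cases the integral over $r$ is $O(D^{-25/8+\eps})$, which is integrable in $x$ since $\frac{25}8>3$.

\step3 The region $D\ge L\log^2L$.\\
Here $Q=q_L(r)$. Lemma~\ref{lem:dec} gives $|\dot r|+|\dot x-V_L(r)|\lesssim_kD^{-k}$ for every $k$, and we still have $|\dot\xi|\lesssim\xi$. By~\eqref{eq:interp}, $Q^{-1}|\Div(Qb)|\lesssim\xi_-^{-\eps}D^{-10}$, which is integrable as $s\lesssim D$. The pointwise bound in the statement is contained in Steps~2 and~3.
\end{proof}

\subsection{The scattering map}
Define
\[\Sigma:=\{(r,\theta)\in\Cc_L\times\T_L^2:\ |r|>2,\ v_L(r)\ne0\},\qquad m:=q_L(r)|v_L(r)|\,dr\,d\theta.\]
The measure $m$ is finite. A point of $\Sigma$ labels the free flight $x=(\theta,0)+tV_L(r)$ at constant $r$. Use $(r,\theta)$ as coordinates and the height $z$ of $x$ as time. By Lemma~\ref{lem:dec} and~\eqref{eq:interp}, the equations of motion then have a right-hand side that decays exponentially in $|z|$, with its derivatives, locally uniformly on $\Sigma$. So every point of $\Sigma$ is the incoming asymptote of exactly one trajectory, which depends smoothly on it. The same holds for outgoing asymptotes.

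An incoming datum is \emph{regular} if its trajectory has no contact and has an outgoing asymptote in $\Sigma$, possibly after an exchange of partners. We denote that asymptote by $S(r,\theta)$. The regular set is open, and $S$ is a diffeomorphism onto its image. Other data are sent to a cemetery point $\dagger$, at which all test functions vanish. Finally, point reflection and the exchange of $x_1,x_2$ show that
\begin{equation}\label{eq:rev}
(x(t),r(t))\mapsto(-x(-t),r(-t))
\end{equation}
maps trajectories to trajectories.

\begin{prop}\label{prop:flux}
We have $\|S_*m-m\|_{TV}\le C$, uniformly in $L$.
\end{prop}

\begin{proof}
Along the trajectory with incoming datum $(r,\theta)$, let $J(t)$ be the density with respect to $m$ of the flux of $Qb$ carried by neighboring trajectories. Then $J(-\infty)=1$. Distinct trajectories are disjoint, so Liouville's formula and Proposition~\ref{prop:liouville} give
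\begin{equation}\label{eq:tube}
\int_\Sigma\int|J'(t)|\,dt\,dm\le\iint|\Div(Qb)|\le C.
\end{equation}
On the regular set, $J(+\infty)$ is the density of the pull-back of $m$ by $S$. Hence $S_*m$ and $m$ differ by at most $C$ on the image of this set. By~\eqref{eq:rev}, the complement of the image has the same measure as the irregular set. It remains to bound the latter.

By~\eqref{eq:tube}, it suffices to show that the irregular data for which $J\ge\frac12$ at all times form a null set. Here $L$ is fixed. Such trajectories stay in the support of $\eta$, where $|\dot\xi|\lesssim\xi$, so they have no contact. Let $\Omega_\ell$ be the set of configurations whose heights differ by at most $\ell$. It has finite $Q$-volume, so almost all these trajectories spend a finite time in it, for every $\ell$. Fix a compact set $\Kc\subset\{|r|>2,\ v_L\ne0\}$. For large $\ell$, a trajectory that leaves $\Omega_\ell$ with $r\in\Kc$ is regular. By Lemma~\ref{lem:dec}, the flux of $Qb$ through the rest of $\partial\Omega_\ell$ is at most $Cm(\{r\notin\Kc\})+o(1)$ as $\ell\uparrow\infty$. This can be made arbitrarily small, which proves the claim.
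\end{proof}

\subsection{The Coulomb logarithm}

\begin{prop}\label{prop:graz}
For every even $\psi\in C_c^\infty(\Oc)$, uniformly for $r$ in compact subsets of $\Oc$,
\[v_L(r)\int_{\T_L^2}\big(\psi(S(r,\theta))-\psi(r)\big)\,d\theta=(\log L)\,\Lc\psi(r)+O(1),\]
where $\psi(S(r,\theta))$ is the value of $\psi$ at the outgoing separation.
\end{prop}

\begin{proof}
Constants depend on the compact set, on a neighborhood of which $v_L\gtrsim1$. By Lemmas~\ref{lem:dec} and~\ref{lem:pair}, for $|x|\ge K_1$ with $K_1$ large,
\begin{equation}\label{eq:symb}
\dot x=V_L(r)+O(|x|^{-3/4}),\qquad\dot r=6\pi F(r)\nabla(Ge)(x)+O(|x|^{-3}).
\end{equation}
These exponents leave room for~\eqref{eq:interp}: derivatives in $r$ preserve the error bounds, and each derivative in $x$ gains a factor $|x|^{-1}$.

\step1 Grazing trajectories.\\
A trajectory is \emph{grazing} if it passes through a point $x=(\beta,0)$, $r=\rho$, with $|\beta|\ge K_2\gg K_1$. Integrate~\eqref{eq:symb} from this point, with $z$ as time. A continuity argument gives $|x|\simeq|\beta|+|z|$ and $r=\rho+O(|\beta|^{-1})$. The distance from $x$ to the straight line of direction $V_L(\rho)$ is $O(|x|^{1/4}+|z|/|\beta|)$. So the trajectory is regular, with asymptotic separations $r^\pm=\rho+k^\pm(\beta,\rho)$, and
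\begin{equation}\label{eq:kick}
k^\pm=O(|\beta|^{-1}),\qquad k:=k^+-k^-=k_0+O(|\beta|^{-7/4}+L^{-1}),
\end{equation}
where
\[k_0(\beta,\rho):=6\pi\int_\R F(\rho)\nabla(\Gc e)\big((\beta,0)+tV(\rho)\big)\,dt.\]
The term $L^{-1}$ comes from replacing $G$ by $\Gc$. Differentiating the equations in $\rho$ gives $|\nabla^n_\rho x|\lesssim|x|$ for $n\ge1$, so~\eqref{eq:kick} also holds for $\rho$-derivatives. By~\eqref{eq:rev}, $k^+(-\beta,\rho)=k^-(\beta,\rho)$.

\step2 For fixed $r$, the non-grazing values of $\theta$ have area $O(1)$.\\
For $z\le-K_1$, equations~\eqref{eq:symb} apply to every $\theta$. Variations in $\theta$ satisfy
\[|\partial_z\delta r|\lesssim|z|^{-3}|\delta y|+|z|^{-2}|\delta r|,\qquad|\partial_z\delta y|\lesssim|\delta r|+|z|^{-7/4}|\delta y|,\]
with $(\delta y,\delta r)\to(\delta\theta,0)$ exponentially at $-\infty$. Hence $|\delta r|\lesssim|z|^{-2}|\delta\theta|$ and $|\delta y-\delta\theta|\lesssim K_1^{-3/4}|\delta\theta|$. The map $\theta\mapsto y|_{z=-K_1}$ is homotopic to the identity, so it is a diffeomorphism of $\T_L^2$ with Jacobian close to $1$. The trajectory is grazing as soon as $|y|\ge CK_2$ at $z=-K_1$, and the claim follows.

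\step3 Conclusion.\\
Let $j(\beta,\rho)$ be the value of $Q\dot z$ at $x=(\beta,0)$, $r=\rho$. It is even in $\beta$, and $j=qv+O(|\beta|^{-3/4})$ together with its $\rho$-derivatives. By the pointwise bound in Proposition~\ref{prop:liouville}, the incoming measure $m$ reads $(1+O(|\beta|^{-2}))\,j\,d\beta\,d\rho$ in the variables $(\beta,\rho)$.

Set $\Delta:=(\psi(r^+)-\psi(r^-))j$, which is odd in $\beta$ and of size $O(|\beta|^{-1})$. Solve $r=\rho+k^-(\beta,\rho)$ for $\rho$, and expand $\Delta$ and the Jacobian of this change of variables. Since $|\beta|^{-3}$ is integrable at infinity, Step~2 gives
\[qv_L\int\big(\psi(S)-\psi\big)d\theta=\int_{|\beta|\ge K_2}\big(\Delta-\Div_\rho(\Delta k^-)\big)(\beta,r)\,d\beta+O(1).\]
The first term integrates to zero, and symmetry gives $-\int\Delta k^-=\frac12\int\Delta k$. By~\eqref{eq:kick}, the right-hand side equals
\[\tfrac12\Div\Big(qv\Big(\int_{|\beta|\ge K_2}k_0\otimes k_0\,d\beta\Big)\nabla\psi\Big)+O(1).\]
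Let $\beta'$ be the orthogonal projection of $(\beta,0)$ onto $V^\perp$, so that $v\,d\beta=|V|\,d\beta'$. As a function of $\beta'$, $k_0$ is homogeneous of degree $-1$, and its Fourier transform at $\kappa\omega\in V^\perp$, $\kappa>0$, is $6\pi iF\Gamma_\omega/(\kappa|V|)$. By Plancherel's theorem, the coefficient of $\log L$ in $\frac v2\int k_0\otimes k_0\,d\beta$ is
\[\frac{36\pi^2}{2|V|(2\pi)^2}\int_{\mathbb S^2\cap V^\perp}F\Gamma_\omega\otimes F\Gamma_\omega\,d\omega=\Dc.\]
By homogeneity, the remainder is bounded together with its derivatives.
\end{proof}

\section{The kinetic equation}\label{sec:FP}

The matrix $\Dc$ is smooth and nonnegative, so its square root is locally Lipschitz, and the diffusion $(r_\tau)$ is uniquely defined until it has left all compact sets. Inside a compact set it agrees with a diffusion whose matrix is compactly supported, and the latter is reversible for $q\,dr$. By monotone convergence, $T_\tau$ is therefore symmetric and contracts $L^p(q\,dr)$ for $1\le p\le\infty$. It\^o's formula gives $T_\tau\psi-\psi=\int_0^\tau T_\sigma\Lc\psi\,d\sigma$ for $\psi\in C_c^\infty(\Oc)$. Thus $T_\tau$ is strongly continuous on $L^1(q\,dr)$ and $L^2(q\,dr)$. As $\int(\Lc\psi)q=0$, we also have
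\begin{equation}\label{eq:loss}
\eps_\psi(\sigma):=\int(\psi-T_\sigma\psi)\,q=o(\sigma)\qquad\text{as $\sigma\downarrow0$}.
\end{equation}

\subsection{Proof of Theorem~\ref{th:relax}}
\step1 $\Dc(r)$ is positive definite unless $r$ is vertical or horizontal.\\
For such $r$, \eqref{eq:signs} shows that $V$ is parallel to neither $e$ nor $r$, and that $e\cdot V>0$. Choose an orthonormal frame with $e_3=V/|V|$, $e=(\sin\iota,0,\cos\iota)$ and $\hat r=(\sin\gamma,0,\cos\gamma)$. Then $\sin\iota$, $\cos\iota$ and $\sin\gamma$ are nonzero. Write $\omega=(\cos a,\sin a,0)$. The third Fourier modes of $a\mapsto\Gamma_\omega$ are nonzero multiples of
\[\Gamma_1=e_1\otimes e_1-e_2\otimes e_2,\qquad\Gamma_2=e_1\otimes e_2+e_2\otimes e_1,\]
and the coefficient of $\cos a$ is $\cos\iota\,\Gamma_3+\frac14\sin\iota\,\Gamma_1$, with $\Gamma_3=e_3\otimes e_1$. So the range of $\Dc$ contains $F\Gamma_1,F\Gamma_2,F\Gamma_3$. Now $F\Gamma_2=s(1-\sB)\sin\gamma\,e_2$. The other two vectors lie in $e_2^\perp$, where their determinant has modulus $\frac12s^2(1-\sA)(2-\sB)\sin^2\gamma$. By~\eqref{eq:signs}, the three vectors are independent.

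\step2 Conclusion.\\
Let $f\in L^2(q\,dr)$. By the spectral theorem, $T_\tau f$ converges in $L^2(q\,dr)$ to an invariant function $f_\infty$. Starting the diffusion from $q\,dr$, we have
\[\E_q\big[(f_\infty(r_1)-f_\infty(r_0))^2;\ \text{not killed}\big]\le2\|f_\infty\|^2-2\langle f_\infty,T_1f_\infty\rangle=0.\]
By Step~1, the diffusion is elliptic in each of the two connected open sets obtained by removing from $\Oc$ the vertical axis and the horizontal plane through $0$. Its transition law dominates a positive density on each of them. So $f_\infty$ is constant on each, and it vanishes since both have infinite measure.

Bounded sets have finite $q$-measure, and $v$ is bounded and tends to $0$ at infinity. By density and $L^1$-contraction, $\int v|T_\tau f|q\to0$ for all $f\in L^1(q\,dr)$. We apply this to $f=1-\frac1q$. Continuity of $\alpha[g_\tau]$ follows from strong continuity.\qed

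\subsection{No return from infinity}
Since $\Dc$ grows like $s^3$, mass can escape in finite time. The following lemma shows that a finite mass cannot come back.

\begin{lem}\label{lem:noreturn}
Let $(n_\tau)$ be nonnegative measures on $\Oc$ with bounded total mass, such that $n_\tau(\psi)=\int_0^\tau n_\sigma(\Lc\psi)\,d\sigma$ for all $\psi\in C_c^\infty(\Oc)$. Then $n_\tau=0$.
\end{lem}

\begin{proof}
We construct a bounded function $\Upsilon>0$ with $\Lc\Upsilon\le C\Upsilon$ that is an admissible test function. Gr\"onwall's lemma then gives $n_\tau(\Upsilon)=0$.

\step1 The operator at infinity.\\
Let $\Dc^\infty$ be given by~\eqref{eq:D} with $F\Gamma=\Gamma r$ and $V=\frac3{4s}(\Id+\hat r\otimes\hat r)e$. It is homogeneous of degree $3$, and invariant under rotations and reflections that fix $e$. Let $\vartheta$ be the polar angle and $\varrho=s\sin\vartheta$. In the orthonormal spherical frame, $\Dc^\infty_{\vartheta\vartheta}>0$ for $0<\vartheta<\pi$. Indeed, for $\omega$ in the meridian plane, $\Gamma_\omega r$ is a nonzero multiple of $V$, which is not radial. Define
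\[\Upsilon_\infty:=s^{-1}e^{-\kappa(\vartheta)},\qquad\kappa':=-\Dc^\infty_{s\vartheta}/\Dc^\infty_{\vartheta\vartheta}.\]
Then
\[\Dc^\infty\nabla\Upsilon_\infty=-\frac{\Upsilon_\infty}s\Big(\Dc^\infty_{ss}-\frac{(\Dc^\infty_{s\vartheta})^2}{\Dc^\infty_{\vartheta\vartheta}}\Big)\hat r.\]
This field is radial, points inwards and is homogeneous of degree $1$, so its divergence is nonpositive.

Near the axis, $V$ makes an angle $\frac\vartheta2+O(\vartheta^3)$ with $e$. Let $a$ be the angle between $\omega$ and the meridian plane. To leading order, the radial and polar components of $\Gamma_\omega r$ are $\frac12s\vartheta\cos a$ and $-\frac12s\vartheta^2\cos a\,(1-\frac12\cos^2a)$. Averaging in $a$ gives
\begin{equation}\label{eq:axis}
\big(\Dc^\infty_{ss},\Dc^\infty_{s\vartheta},\Dc^\infty_{\vartheta\vartheta}\big)\sim c\,s^3\vartheta^2\,\big(32,\,-20\vartheta,\,13\vartheta^2\big).
\end{equation}
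These coefficients are analytic in $\vartheta$, and the same holds at $\vartheta=\pi$. Therefore $\Upsilon_\infty\simeq s^{-1}(\sin\vartheta)^{-20/13}$ and $|\nabla^k\Upsilon_\infty|\lesssim\varrho^{-k}\Upsilon_\infty$. All we need is that $1\le\frac{20}{13}\le2$.

\step2 The Lyapunov function.\\
By~\eqref{eq:far}, $|V|^{-1/2}F\Gamma_\omega$ differs from its homogeneous counterpart by $O(s^{-1/2})$, with gradient $O(s^{-3/2})$. The counterpart is $O(s^{1/2}\varrho)$, with gradient $O(s^{1/2})$. For large $s$ we thus have $\Dc-\Dc^\infty=O(1+\varrho)$ and $\nabla(\Dc-\Dc^\infty)=O(1)$. It follows that $\Lc\Upsilon_\infty\le C\Upsilon_\infty$ where $s$ is large and $\varrho\ge1$.

Let $\Phi$ be smooth, concave and nondecreasing, with $\Phi(a)=a$ near $0$ and $\Phi$ constant on $[1,\infty)$. Set $\Upsilon:=\Phi(R_0\Upsilon_\infty)$. For large $R_0$, this function is constant outside the region just described. By concavity, $\Lc\Upsilon\le C\Upsilon$ on $\Oc$. Moreover, $\Upsilon\,s\sin^2\vartheta\lesssim1$.

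\step3 Cut-offs.\\
For a cut-off $\chi_R=\chi(s/R)$, the above bounds and~\eqref{eq:axis} give
\[\Upsilon|\Lc\chi_R|+|\nabla\chi_R\cdot\Dc\nabla\Upsilon|\lesssim\Upsilon\,(1+s\sin^2\vartheta)\lesssim1.\]
Near contact, let $\zeta(s)$ satisfy $\zeta'=1/(s(1-\sA))$, so that $\zeta\to-\infty$ as $s\downarrow2$. By~\eqref{eq:BG}, $\Lc=\sum_{k,l}X_kc_{kl}X_l$, where $X_k=F\Gamma^k\cdot\nabla$ for a basis $(\Gamma^k)$ of trace-free matrices, and $c_{kl}$ is a smooth function of $V$. We have $X_l\zeta=\hat r\cdot\Gamma^l\hat r$, and Lemma~\ref{lem:tame} shows that $X_k\hat r$ and $X_kc_{kl}$ are bounded near contact. Hence $\Lc$ is bounded on the cut-offs $\chi(-\zeta/R)$, uniformly in large $R$. All cut-off errors are bounded and tend to zero pointwise. As the mass is finite, $n_\tau(\Upsilon)\le C\int_0^\tau n_\sigma(\Upsilon)\,d\sigma$.
\end{proof}

\section{Dilute limit}\label{sec:dilute}

\subsection{A Lorentz gas for pairs}
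By Proposition~\ref{prop:flux}, we can choose a compact set $\Sigma_L$ of regular data such that $\|S_{L*}m-m\|_{TV}\le C$, where $S_L=S$ on $\Sigma_L$ and $S_L=\dagger$ elsewhere.

We define an auxiliary dynamics $\Psi_t$. A state consists of a separation $r$ and of the configuration $Y$ of single spheres, seen from the midpoint of the pair. Between encounters, $r$ is constant and $Y$ is translated with velocity $-V_L(r)$. When a point of $Y$ reaches a position $(-\theta,0)$, the datum $(r,\theta)$ is instantly replaced by $S_L(r,\theta)$. The other points receive the net displacement that the three-body encounter gives to the fluid at infinity, relative to the pair. This consists of a common vertical vector and of two horizontal vectors, one for the points above and one for those below. These vectors are smooth functions of $(r,\theta)$. If encounters accumulate, the state is sent to $\dagger$.

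Let $\Pi_\lambda$ be the Poisson law of intensity $\lambda$ on $\Cc_L$, and let $\mu:=q_L\,dr\otimes\Pi_\lambda$. This measure is invariant under the free flight $\Psi^0_t$, and its flux of encounters is $\lambda\,m\otimes\Pi_\lambda$. The above displacements preserve $\Pi_\lambda$. The path $t'\mapsto\Psi_{t-t'}\Psi^0_{t'}$ only changes at the encounters of the free flight, and summing these changes gives
\[\Psi_t\mu-\mu=\lambda\int_0^t\Psi_{t-t'}\big((S_{L*}m-m)\otimes\Pi_\lambda\big)\,dt'.\]
Hence, including the mass at $\dagger$,
\begin{equation}\label{eq:inv}
\|\Psi_t\mu-\mu\|_{TV}\le C\lambda t=\frac{C\tau}{\log L}.
\end{equation}
Note that this estimate allows the pair to meet the same sphere many times.

\begin{prop}\label{prop:marked}
Let $f$ be even and compactly supported in $\Oc$, with $0\le f\le1$. Let $\nu^L_\tau$ be the $r$-marginal of $\Psi_t(fq\,dr\otimes\Pi_\lambda)$ at $t=\tau/(\lambda\log L)$. As $\lambda\downarrow0$ and then $L\uparrow\infty$, the measure $\nu_\tau^L$ converges vaguely on $\Oc$ to $(T_\tau f)q\,dr$.
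\end{prop}

\begin{proof}
We measure time in units of $(\lambda\log L)^{-1}$. It suffices to consider sequences $L\uparrow\infty$ along which $\lambda\downarrow0$ sufficiently fast. Let $\psi\in C_c^\infty(\Oc)$ be even and nonnegative, and let $\Kc\subset\Oc$ be a compact annulus. Below, $o(1)$ refers to the limit $L\uparrow\infty$ followed by $\Kc\uparrow\Oc$. The law of the paths under consideration is dominated by that of the paths started from $\mu$.

\step1 Motion through fresh spheres.\\
Call the pair \emph{fresh} if it moves downwards and has met none of the spheres now below it. It can only reverse direction at an encounter. So, conditionally on its past, the spheres below a fresh pair have the law $\Pi_\lambda$, up to an error $O_L(\lambda)$ per encounter due to the bounded vertical displacements. A fresh pair stays fresh while $r\in\Kc$. Until it leaves $\Kc$, its separation is thus a Markov jump process with generator
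\[\frac{v_L(r)}{\log L}\int\big(\psi(S(r,\theta))-\psi(r)\big)d\theta.\]
We have replaced $S_L$ by $S$, which affects a negligible mass by~\eqref{eq:inv}. Proposition~\ref{prop:graz} and the convergence theorem for stopped martingale problems~\cite[Ch.~4]{EK} show that this process converges locally to the diffusion generated by $\Lc$. Consequently, in $L^1(q\,dr)$,
\begin{equation}\label{eq:markov}
\E_r\big[\psi(r_\sigma);\ r\text{ stays in $\Kc$ on }[0,\sigma]\big]=T_\sigma\psi(r)+o(1).
\end{equation}

\step2 Arrivals from outside $\Kc$.\\
Start from $\mu$. By~\eqref{eq:inv}, the state has the law $\mu$ at times $\tau$ and $\tau+\sigma$, up to $o(1)$. Subtracting the contribution~\eqref{eq:markov} of the paths that stay in $\Kc$, we get
\begin{equation}\label{eq:arrive}
\E_\mu\big[\psi(r_{\tau+\sigma});\ r\text{ does not stay in $\Kc$ on }[\tau,\tau+\sigma]\big]\le\eps_\psi(\sigma)+o(1).
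\end{equation}

\step3 Close pairs are fresh.\\
By Lemma~\ref{lem:static}, the total distance traveled upwards before time $\tau$ is at most $C\tau/(L\lambda\log L)$. The vertical displacements at encounters add $o(\lambda^{-1})$ with high probability, since the gaps between single spheres are of order $\lambda^{-1}$ and speeds are bounded. A pair that stays in $\Kc$ during $[\tau-\sigma,\tau]$ travels at least $c_\Kc\sigma/(\lambda\log L)$ downwards. For large $L$, it is therefore fresh at time $\tau$. By~\eqref{eq:arrive}, with $\sigma\downarrow0$, pairs that are not fresh at time $\tau$ contribute nothing to the limit of $\nu_\tau^L(\psi)$.

\step4 Conclusion.\\
Extract vague limits $\nu_\tau$ for $\tau$ in a countable dense set containing the time of interest. They have bounded mass, and $\nu_\tau\le q\,dr$ by~\eqref{eq:inv}. Steps~1--3 give
\[0\le\nu_{\tau+\sigma}(\psi)-\nu_\tau(T_\sigma\psi)\le\eps_\psi(\sigma).\]
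By~\eqref{eq:loss}, $\nu_\tau$ extends continuously to all times and satisfies $\frac d{d\tau}\nu_\tau(\psi)=\nu_\tau(\Lc\psi)$. The first inequality gives $\nu_\tau\ge(T_\tau f)q\,dr$. The latter measure solves the same equation with the same initial datum, so the difference vanishes by Lemma~\ref{lem:noreturn}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:kin}}\label{sec:proofkin}
\step1 The auxiliary dynamics.\\
Let $\mathfrak g_t$ be the $r$-marginal of $\Psi_t(dr\otimes\Pi_\lambda)$. We claim that, as $\lambda\downarrow0$ and then $L\uparrow\infty$,
\begin{equation}\label{eq:model}
\mathfrak g_t(\dagger)\to0,\qquad\mathfrak g_t(\psi)\to\int\psi g_\tau,\qquad\mathfrak g_t(v_L)\to-|B|\alpha[g_\tau].
\end{equation}
Write $dr=q_L\,dr-(q_L-1)\,dr$. The first part is invariant up to~\eqref{eq:inv}, and by Lemma~\ref{lem:static},
\[\int v_Lq_L\to-|B|\alpha[1]+\int v(q-1).\]
Up to an arbitrarily small mass, uniformly in $L$, the second part is a linear combination of two measures as in Proposition~\ref{prop:marked}. Their evolutions are dominated by $q_L\,dr$ up to a vanishing mass, so they do not concentrate at contact. They have bounded mass, and $|v_L|\lesssim R^{-1}$ for $|r|\ge R$ and $L\ge R$. We may therefore test their convergence against $\psi$ and $v_L$. This proves~\eqref{eq:model}.

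\step2 Shadowing.\\
Fix $N$, $L$ and $\delta>0$, and a compact set $\Kc_L\subset\{|r|>2,\ v_L\ne0\}$. Constants may now depend on them, and $H\simeq\lambda^{-1}\uparrow\infty$, with $t=O(H)$. Consider an initial state made of one pair with $r\in\Kc_L$ and of single spheres, all other vertical gaps being at least $\delta H$. Assume that its $\Psi$-orbit is not killed before time $t$, and that the pair is then at vertical distance at least $\delta H$ from all single spheres. This orbit has a bounded number of encounters.

Compare the true and auxiliary dynamics, modulo translations, each time the pair is halfway between two encounters. Between such times, only three spheres come within $\delta H/4$ of one another. By Lemma~\ref{lem:dec}, they follow the three-body equations up to an error $O(e^{-cH})$, and the other spheres follow the fluid at infinity. Along trajectories with data near $\Sigma_L$, the linearized three-body flow grows polynomially, and the trajectories approach their asymptotes exponentially. The true transition map is thus $O(e^{-cH})$-close to the auxiliary one, which is $O(H^C)$-Lipschitz, and the transition times differ by $O(1)$.

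After finitely many iterations, the true configuration at time $t$ still consists of one pair and of isolated spheres. If $r_t$ is the auxiliary separation, then
\[r_*(t)=\pm r_t+o(1),\qquad\Wc(t)=2v_L(r_t)+o(1).\]
We take $M_0:=1+2\sup_L\|v_L\|_\infty$.

\step3 Counting initial configurations.\\
Let $\ell=\log^2H$. Two vertical gaps are smaller than $\ell$ with probability $O(\ell^2H^{-2})=o(\phi)$. If no gap is smaller than $\ell$, Lemma~\ref{lem:dec} shows that relative velocities and $\Wc$ are $O(H^{-10})$ up to time $t$. Our observables are bounded, so both cases are negligible.

In the remaining case there is one pair. Its separation has density $(1+o(1))\frac{(N-1)\lambda}2$, and the other spheres are asymptotically independent and uniform. Unless one of them is initially within vertical distance $2\ell+t|v_L(r)|$, the pair stays isolated. So the separations $r\notin\Kc_L$ contribute at most $C\int_{\Kc_L^c}|v_L|+o(1)$ to the normalized expectations, in both dynamics. This is arbitrarily small for large $\Kc_L$, as $v_L$ is integrable.

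For $r\in\Kc_L$, the pair can only reach a slab containing on average $O_{L,\tau}(1)$ spheres. As $N\uparrow\infty$, their law converges to $\Pi_\lambda$ in total variation, and the probability that this slab meets an end of $[0,H]$ tends to zero. The hypotheses of Step~2 then fail on a set of negligible weight. For killing this is~\eqref{eq:model}. For the conditions on gaps, let $\delta\downarrow0$, and use~\eqref{eq:inv} at time $t$, noting that $dr$ is dominated by a multiple of $q_L\,dr$ outside an arbitrarily small neighborhood of contact. Hence, up to errors that vanish under $\Lim$,
\[\frac2{N\lambda}\E[\psi(r_*(t))]=\mathfrak g_t(\psi),\qquad\frac1{N\lambda}\E[\Wc(t)\mathbf1_{|\Wc(t)|\le M}]=\mathfrak g_t(v_L),\qquad\frac1{N\lambda}\mathbb P[|\Wc(t)|>M]=0.\]
The theorem follows from~\eqref{eq:model}.\qed

\subsection{Proof of Theorem~\ref{th:thermo}}
Fix $L$, on which constants may depend, and let $h=(\lambda L^2)^{-1}$, so that $t=O(h)$. Since $\psi\ge0$, it suffices to show that most initial pairs with $r\in\Kc_L$ follow the auxiliary dynamics. Adding one sphere excludes a volume fraction $O(\phi)$. The initial $k$-point densities are therefore at most $(2\lambda)^k$, and they equal $\lambda^k(1+O_k(\phi+\frac1N))$ on disjoint configurations. Condition on a pair at height $0$, far from the ends, and let $Z_R=\{|z|\le Rh\}$. The other spheres in $Z_R$ are asymptotically Poisson for every fixed $R$. For large $R_0$, with probability close to $1$, every slab $Z_R$ with $R\ge R_0$ initially contains at most $20R$ spheres.

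\step1 A speed bound that is uniform in $N$.\\
Suppose that, at some time, every $Z_R$ with $R\ge R_0$ contains at most $40R$ spheres. Then each component of $Z_{2R}\setminus Z_R$ contains an empty slab of height $h/100$. In the middle of such a slab, $u$ is a horizontal constant up to $e^{-ch}$ times its norm in the slab. Test~\eqref{eq:stokes} with $u$ cut off to these constants. Poincar\'e's inequality for $e\cdot u$ on horizontal sections gives, for $E(R):=\int_{Z_R}|\nabla u|^2$,
\[E(R)\lesssim R+e^{-ch}E(2R).\]
The total energy is finite, so iteration gives $E(R)\lesssim R$. Vertical speeds in $Z_R$ are thus $O(\sqrt R)$. For large $R_0$, no sphere can then cross $Z_{2R}\setminus Z_R$ in time $t$. By a continuity argument, the counting assumption and the speed bound hold on $[0,t]$.

\step2 Conclusion.\\
The same cut-off shows that a group of spheres in $Z_{4R_0}$, bounded by empty slabs of height $\delta h$, moves as if it were alone, up to a horizontal translation and an error $O(e^{-c\delta h})$. Choose $\delta$ so small that, with probability close to $1$, all initial gaps in $Z_{4R_0}$ except that of the pair exceed $4\delta h$.

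Call a sphere \emph{disturbed} once it has been outside $Z_{3R_0}$, or within vertical distance $\delta h$ of a disturbed sphere. The two fronts of the disturbed set move at speed $O(\sqrt{R_0})$, and they jump by at most $\delta h$ per sphere. For large $R_0$ and small $\delta$, they do not reach $Z_{2R_0}$ before time $t$. The auxiliary pair stays in $Z_{R_0}$. So Step~2 of Section~\ref{sec:proofkin} applies to the undisturbed spheres. Distinct initial pairs of this kind give distinct pairs at time $t$. Summing over them and using~\eqref{eq:model} proves the theorem.\qed

\section{Physical interpretation}

For spheres of radius $a$ in a column of width $L$, Theorem~\ref{th:kin} says that Batchelor's coefficient describes a well-stirred suspension until it has settled over a distance of order $a/(\phi\log(L/a))$. After that, the microstructure is produced by sedimentation itself. The final distribution is isotropic, although gravity and $\Dc$ are not. The reason is~\eqref{eq:BG}: the same density is invariant under every linear flow, so the statistics of the strain only affect the speed of relaxation.

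The sign of the effect has a simple explanation. Integrating~\eqref{eq:qode} and using~\eqref{eq:far} gives
\[\frac1{|B|}\int_\Oc(q-1)=3+\frac1{|B|}\int_\Oc\sB q\ \ge3.\]
Each sphere thus gains on average at least $3\phi$ neighbors, many of them near contact, where pairs fall between $38\%$ and $55\%$ faster than a single sphere. This compensates part of the backflow. As noted in~\cite{CS}, the resulting coefficient is consistent with experiments on non-Brownian spheres, where values close to $4$ were reported~\cite{HaHo}.

The error in~\eqref{eq:inv} is only logarithmically small. On the longer time scale $\phi^{-1}$, a typical close pair may undergo a close triple encounter, and three-body motion is then expected to be chaotic~\cite{Jan}. The behavior on that scale, and the existence of a statistically steady state, remain open.

\appendix
\section{Estimates up to contact}\label{app}

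We prove Lemma~\ref{lem:tame}. For a narrow gap, use coordinates $x_\parallel$ along $\hat r$ and $x_\perp$ across it, centered at $X$, with $\varrho=|x_\perp|$. The gap is the region $\{\varrho\le\frac12,\ |x_\parallel|\le h\}$, where now
\[h=\tfrac\xi2+1-\sqrt{1-\varrho^2}\simeq\xi+\varrho^2.\]
For a field $w$ vanishing on one of the spheres, Poincar\'e's inequality across the gap gives
\begin{equation}\label{eq:hardy}
\|w/h\|_{L^2(\mathrm{gap})}\lesssim\|\nabla w\|_{L^2}.
\end{equation}

\subsection{Proof of Lemma~\ref{lem:tame}(i)}
Let $a$ be a small displacement in the scaled variables. We realize it by a diffeomorphism $\Theta_a$, smooth in $a$, that is a rigid motion near each sphere and is the identity outside disjoint balls of radius at most $L/2$. Translations and rotations are simply cut off at the relevant scale. A narrow gap is varied by $\Theta_a=\mathrm{id}+a\xi\zeta\hat r$, where $\zeta=\pm1$ near the two spheres, and $\zeta$ is a smooth function of $x_\parallel/h$ in the gap.

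In all cases, $|\partial_a^k\nabla\Theta_a|\lesssim1$ and $|\partial_a^k\nabla^2\Theta_a|\lesssim W$. The weight $W$ is a sum of terms $R^{-1}\mathbf1_{B_R}$, one for each cut-off scale $R$, and possibly of $\xi h^{-2}\mathbf1_{\mathrm{gap}}$. Let $w$ be rigid in the spheres, and let $\bar w$ be its mean over one of the disjoint balls. On that ball,
\begin{equation}\label{eq:weight}
\|W(w-\bar w)\|_{L^2}\lesssim\|\nabla w\|_{L^2}.
\end{equation}
For the terms $R^{-1}\mathbf1_{B_R}$, this is the Poincar\'e--Sobolev inequality. In the gap, subtract the rigid motion of one sphere, and use~\eqref{eq:hardy} together with $\int_{\mathrm{gap}}\xi^2h^{-4}\lesssim1$.

In each ball, apply to $w-\bar w$ the Piola transform $w\mapsto(\nabla\Theta_a\,w/\det\nabla\Theta_a)\circ\Theta_a^{-1}$, and add $\bar w$ back. This identifies the spaces of rigid divergence-free fields of the two configurations. By~\eqref{eq:weight}, the pulled-back Dirichlet form has bounded $a$-derivatives of all orders, so it is uniformly coercive for small $a$. The work of the forces also has bounded derivatives. Hence so does the pulled-back solution. Relative velocities are bounded by $CD$ times its norm, and the claim for $b_i-b_j$ follows. The same argument applies to $V_L$ and $V$. It also applies to $\Rc[w]$: if $\tilde w=w$ on $B_{2s}(X)$, then $P\tilde w$ is driven by a force supported outside that ball, where we can take $\Theta_a=\mathrm{id}$.\qed

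\subsection{Proof of Lemma~\ref{lem:tame}(ii)}
Only small $\xi$ requires an argument, and we may assume $w(X)=0$. Let $U$ be the whole-space Stokes flow equal to $\hat r$ on the first sphere and to $-\hat r$ on the second. By symmetry, the flow driven by the forces $(\hat r,-\hat r)$ is $2U/\|U\|^2$. Hence
\[\hat r\cdot(\Rc_1-\Rc_2)[w]=2\langle U,\tilde w\rangle/\|U\|^2.\]
We can choose $\tilde w$ supported in $B_{3s}(X)$ with $|\nabla\tilde w|\lesssim[w]$. So it suffices to prove
\begin{equation}\label{eq:squeeze}
\|U\|^2\gtrsim\xi^{-1},\qquad\|\nabla U\|_{L^1(B_{3s}(X))}\lesssim1.
\end{equation}
Let $U'$ be the usual lubrication field. In the gap, it has the axisymmetric stream function $\frac12\varrho^2\varphi(x_\parallel/h)$, with $\varphi(a)=\frac12(3a-a^3)$. It is extended elsewhere, uniformly smoothly in the fluid, with compact support and with the same values as $U$ in the balls. In the gap, $U'_\perp=-\frac{x_\perp}{2h}\varphi'(x_\parallel/h)=O(h^{-1/2})$ and $U'_\parallel=O(1)$. A transverse derivative costs $h^{-1/2}$, and an axial one costs $h^{-1}$. Direct integration gives~\eqref{eq:squeeze} for $U'$.

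Finally, $\partial_\parallel^2U'_\perp=\frac32x_\perp h^{-3}$ is the gradient of a function $p_0(\varrho)$. With $p=p_0+\partial_\parallel U'_\parallel$, we have in the gap
\[\triangle U'-\nabla p=\big(\triangle_\perp U'_\perp-\nabla_\perp\partial_\parallel U'_\parallel,\ \triangle_\perp U'_\parallel\big)=O(h^{-3/2}).\]
Since $\int_{\mathrm{gap}}h^{-1}\lesssim1$, testing against $U-U'$ and using~\eqref{eq:hardy} gives $\|U-U'\|\lesssim1$. This proves~\eqref{eq:squeeze}.\qed

\end{document}
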